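# The inverse spectral problem for almost-toric systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly what the semiclassical joint spectrum knows about an almost-toric integrable system in dimension four. No circle action is assumed, and focus-focus fibers may have any number of pinches. The spectrum determines the system up to one ambiguity: the cyclic order of the pinches on each fiber. The system is therefore spectrally determined if every fiber has at most two pinches, which is always the case on a cotangent bundle. Conversely, every reordering is realized by commuting Berezin–Toeplitz operators with exactly the same joint spectrum. In particular, the inverse spectral conjecture does not extend to non-simple semitoric systems.

## 1. Introduction

Let $(M,\omega)$ be a connected symplectic four-manifold. An *almost-toric system* is a proper integrable system $F:M\to\mathbb R^2$ with connected fibers, whose singularities are non-degenerate and have no hyperbolic component. An *isomorphism* from $F$ to $F'$ is a symplectomorphism $\varphi$ with $F'\circ\varphi=F$.

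Pelayo, Ratiu and Vũ Ngọc [PRV] gave criteria for the connectivity of the fibers, recently extended by Si [Si]. They proposed these systems as a setting for the spectral theory of quantum integrable systems. The central question of that program is whether the joint spectrum determines the classical system [PV2, Question 3.2]. The best previous results known to us are the following.

- The answer is yes for compact toric systems (Charles, Pelayo and Vũ Ngọc [CPV]).
- The answer is yes for *simple semitoric* systems (Le Floch and Vũ Ngọc [LV], after [LPV]), as conjectured in [PV1, Conjecture 9.1]. Semitoric means that $F_1$ is proper and generates an effective circle action. Simple means that each level of $F_1$ has at most one focus-focus point. The authors of [LV] ask about more general systems, in particular those with multiply pinched fibers, where "a negative answer seems plausible".
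- The integral affine structure, which is what the leading Bohr–Sommerfeld rules detect, does not determine the system once fibers may have two or more pinches (Tang [T1]).

We answer the question for all almost-toric systems.

A focus-focus fiber is a cycle of Lagrangian spheres. Each of its critical points, or *pinches*, carries a formal power series, its *Eliasson jet*. These jets, in cyclic order, form the *necklace* of the fiber. We call $F'$ a **shuffle** of $F$ if the two systems have the same image, focus-focus values and period lattice, and each necklace of $F'$ is a rearrangement of the corresponding necklace of $F$. Precise definitions are in §2. "Isospectral" means that the joint spectra agree, with multiplicities, up to $O(\hbar^\infty)$.

**Theorem A.** *If two quantum almost-toric systems are isospectral, then their classical limits $F,F'$ are shuffles of each other. A shuffle of $F$ is determined up to isomorphism by its necklaces. Hence there are at most $\prod_c(k_c-1)!$ possibilities for $F'$, where $k_c$ is the number of pinches over the focus-focus value $c$.*

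**Theorem B.** *Let $P$ be a quantum almost-toric system of Berezin–Toeplitz operators, with classical limit $F$. Rearrange the necklaces of $F$ in any way. There is a quantum almost-toric system $P'$ on the same Hilbert spaces whose classical limit is a shuffle of $F$ with these necklaces. For every $\hbar$, the joint spectra of $P$ and $P'$ are exactly equal, with multiplicities.*

**Corollary C.** *Suppose that every fiber of $F$ has at most two pinches. This is automatic if $M$ is a cotangent bundle, or if $M$ is compact with $b_2^-\le1$. Then the joint spectrum determines $(M,\omega,F)$ up to isomorphism among all almost-toric systems.*

This applies to the spherical pendulum, the main example of [PRV]. Its angular momentum is not proper, so it is not covered by the global theorem of [LV].

**Corollary D.** *For every $k\ge3$, there is a compact Kähler surface carrying $(k-1)!$ quantum semitoric systems with identical joint spectra, whose classical limits are pairwise non-isomorphic. They remain distinct under the weaker semitoric equivalence $F'\circ\varphi=(F_1,f(F))$ with $\partial_2f>0$. At least $(k-1)!/2$ of them remain distinct even if $\varphi$ is only required to be a diffeomorphism.*

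One shuffle has an elementary explanation. Complex conjugation preserves the spectrum, replaces $\omega$ by $-\omega$, and reverses all necklaces. For $k\ge4$, the last assertion of Corollary D shows that the others cannot all be explained this way.

Our uniqueness theorem uses the spectrum to all orders in $\hbar$. In the simple semitoric case, [LV] needs it only modulo $O(\hbar^2)$ and also provides algorithms.

**Method.** Recovering a Birkhoff normal form from a trace is a known idea [ISZ, GPU]. Here several equilibria contribute to the same trace, possibly with identical linearizations, and we must separate them (§4). For Theorem B, we show that any two pinches on a fiber lie in balls near whose boundaries the *quantum* systems are isomorphic. We exchange these balls (§5) and transplant eigenfunctions (§6), in the spirit of Buser [Bu].

## 2. Setting and standard facts

On $\mathbb R^4$ write $z=(x,\xi)$ and
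$$q_1=x_1\xi_2-x_2\xi_1,\qquad q_2=x\cdot\xi,\qquad |q|=|x||\xi|.$$
Signs are chosen so that the Hamiltonian vector field of $q_2$ is $X_{q_2}=x\partial_x-\xi\partial_\xi$. We identify functions on $\mathbb R^2$ with their pullbacks by $F$.

### 2.1. Classical facts

Let $B=F(M)$. The *period lattice* $\Lambda$ is spanned, at each regular value, by the differentials of action variables.

**(F1)** [MZ, PRV, Z1] The set $B$ is closed in $\mathbb R^2$ and is a surface with corners. Near a fiber over $\partial B$, the map $F$ is the standard toric moment map of $\mathbb C^2$ or $\mathbb C\times T^*S^1$, followed by a local diffeomorphism. The interior critical values form a closed discrete set $C$.

The fiber over $c\in C$ consists of focus-focus points $m_j$, $j\in\mathbb Z/k$, and cylindrical orbits $\Gamma_j$ joining $m_j$ to $m_{j+1}$. If $k\ge2$, each $S_j=\overline{\Gamma_j}$ is an embedded Lagrangian sphere. The monodromy of $\Lambda$ around $c$ is non-trivial. Its invariant sublattice is $\mathbb Z\,dJ$, where $J$ is smooth near $c$, vanishes at $c$, and generates a circle action near the fiber.

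When working near $c\in C$, we fix such a $J$. We make an affine change of coordinates so that $c=0$ and $dJ(0)=dc_1$, and we put $H=c_2$. These choices involve only $\Lambda$, and we make the same choices for systems with the same $\Lambda$.

**(F2)** (Eliasson's theorem; see [VW] and [V2, Lemmas 4.1 and 5.1].) Each $m_j$ has a Darboux chart, called an *Eliasson chart*, in which
$$q=(J,g_j)\circ F,\qquad \partial_2g_j(0)>0.$$
The Taylor series of $g_j$ does not depend on the chart. Every germ with this Taylor series occurs for some chart.

This Taylor series is the *Eliasson jet* of $m_j$. Number the pinches so that $X_H$ flows from $m_j$ to $m_{j+1}$. The *necklace* is the list of jets $(g_1,\dots,g_k)$ up to cyclic permutation.

### 2.2. Quantum facts

We consider two quantizations.

- **(T)** $M$ is compact Kähler with prequantum bundle $L$. The operators are Berezin–Toeplitz operators on $H^0(M,L^{1/\hbar})$, with $1/\hbar\in\mathbb N$.
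- **(Ψ)** $M=T^*X$, where $X$ is $\mathbb R^2$ or a closed surface. The operators are classical $\hbar$-pseudodifferential operators.

A *quantum almost-toric system* is a pair $P=(P_1,P_2)$ of commuting self-adjoint operators whose principal symbol $F$ is almost-toric. In case (Ψ) we assume, as usual, that $1+P_1^2+P_2^2$ is elliptic for an order function tending to infinity.

Let $\Sigma_\hbar$ be the joint spectrum, with multiplicities. Two systems are *isospectral* if, for each compact $K\subset\mathbb R^2$, there is a bijection between submultisets of $\Sigma_\hbar$ and $\Sigma'_\hbar$, containing all their points in $K$, that moves points by $O(\hbar^\infty)$.

We use the following facts. See [Zw, Cb] for (Ψ), and [BG, Ch1, Ch2, KS] for (T).

**(Q1)** Operators have full symbols in $C^\infty(M)[[\hbar]]$, which multiply by a bidifferential star product. Self-adjoint operators have real symbols, and $\frac i\hbar[a,b]=X_{a_0}b_0+O(\hbar)$. We write $p$ for the symbol of $P$.

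**(Q2)** A small Darboux chart is quantized by a microlocally unitary operator $U$ into $L^2(\mathbb R^2)$. It conjugates operators to Weyl pseudodifferential operators and identifies the symbol algebra with the Moyal algebra. An operator microlocalized in the chart, with Weyl symbol $a$, has trace $\sim(2\pi\hbar)^{-2}\int a\,dz$. We call $U$ a *quantum chart*.

**(Q3)** For $f\in C_c^\infty(\mathbb R^2)$, the operator $f(P)$ is compactly microlocalized, with symbol
$$f_\star(p)(z)=\sum_\alpha\frac{\partial^\alpha f(c)}{\alpha!}(p-c)^{\star\alpha}(z)\Big|_{c=F(z)}.$$
Finitely many terms contribute to each power of $\hbar$.

**(Q4)** Near a regular value, $\Sigma_\hbar$ agrees up to $O(\hbar^\infty)$ with the image of a translate of $\hbar\mathbb Z^2$ under a map $G_\hbar$. Here $G_\hbar=G_0+O(\hbar)$ in $C^\infty$, and $G_0^{-1}$ is a pair of action variables.

Theorem A uses only these four properties. Theorem B uses one more.

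**(Q5)** In case (T), the characteristic class of the star product is a linear combination of $[\omega]/\hbar$ and $c_1(M)$ [KS]. Two star products on a symplectic manifold with the same class are equivalent [GR].

## 3. The period lattice and the necklaces determine the system

The next proposition is a version of known classifications [Z2, PT, T2]. We prove it because we need non-compact bases and isomorphisms that preserve $F$ itself.

**Proposition 1.** *Two almost-toric systems with the same $B$, $C$, $\Lambda$ and necklaces are isomorphic.*

*Proof.* **Local isomorphisms.** Near regular values they exist by the action-angle theorem. Near a boundary value, the two toric models differ by an element of $GL_2(\mathbb Z)$ preserving the quadrant or half-plane. Such an element lifts to the model.

Now let $D$ be a small disc around $0\in C$, and let $\Omega^*=F^{-1}(D\setminus0)$. By (F2), there are isomorphisms $\varphi_j$ from Eliasson balls around $m_j$ to Eliasson balls around $m'_j$.

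Take a Lagrangian section $\sigma$ through the outgoing disc of $m_1$. Moving $\sigma$ and $\varphi_1\sigma$ by the joint flows defines an isomorphism
$$\psi:\Omega^*\cup\Gamma_1\to\Omega'^*\cup\Gamma_1'.$$
Indeed, the stabilizers agree: they are $2\pi\Lambda$ on regular fibers and $2\pi\mathbb Z\,dJ$ on the cylinders. Regular fibers meet the Eliasson ball in connected sets, so $\psi=\varphi_1$ on those sets.

Take next a Lagrangian section through the incoming disc of $m_2$. Its images under $\psi$ and $\varphi_2$ are Lagrangian sections through $\Gamma'_1$. They therefore differ by the time-one flow of a smooth function of $F'$. After composing $\varphi_2$ with this flow, we have $\varphi_2=\psi$ on the regular fibers in the second ball. As before, $\varphi_2$ then extends $\psi$ over $\Gamma_2$.

Continuing, we see that $\psi|_{\Omega^*}$ extends smoothly across every $m_j$ and $\Gamma_j$. The extensions are compatible because $\Omega^*$ is dense. They give an isomorphism over $D$.

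**Gluing.** Let $\mathcal A$ be the sheaf of smooth functions on $B$ whose Hamiltonian flow at time $2\pi$ is the identity. It is locally constant off $C$. The quotient $\mathcal G=C_B^\infty/\mathcal A$ acts by automorphisms through time-$2\pi$ flows. Off $C$ the system is locally toric, and every local automorphism is of this form [LT, §7].

Choose a cover in which each point of $C$ lies in only one open set. The local isomorphisms give an obstruction to gluing in
$$H^1(B,\mathcal G)\cong H^2(B,\mathcal A).$$
Let $\mathcal D$ be a union of small disjoint closed discs around the points of $C$, and let $B^\circ=B\setminus\operatorname{int}\mathcal D$. Radial contraction gives $H^2(\mathcal D,\mathcal A)=0$. Excision and Poincaré–Lefschetz duality give
$$H^2(B,\mathcal D;\mathcal A)=H^2(B^\circ,\partial\mathcal D;\mathcal A)\cong H_0^{\rm lf}(B^\circ,\partial B;\mathcal A).$$
The last group vanishes, because $B^\circ$ is connected and either is non-compact or contains a non-empty $\partial B$. Hence $H^2(B,\mathcal A)=0$. ∎

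## 4. The spectrum determines the unordered jets

Let $P$ and $P'$ be isospectral. Then $\operatorname{Tr}f(P)-\operatorname{Tr}f(P')=O(\hbar^\infty)$ for $f\in C_c^\infty$. The leading term of the trace gives the pushforward of Liouville measure, whose support is $B$. So $B=B'$.

Let $c$ be a regular value of both systems, and let $\lambda_\hbar\in\Sigma_\hbar$ tend to $c$. By (Q4), $(\Sigma_\hbar-\lambda_\hbar)/\hbar$ converges locally to the lattice dual to $\Lambda_c$. So $\Lambda=\Lambda'$ off $C\cup C'$. Monodromy then gives $C=C'$.

It remains to recover the jets over a fixed value $0\in C$.

### 4.1. Normal forms

Call $\Phi\in\mathbb R[[c_1,c_2,\hbar]]^2$ *admissible* if
$$\Phi(c;\hbar)=Ac+\hbar\mu+O\big((c,\hbar)^2\big),\qquad A=\begin{pmatrix}1&0\\ \alpha&\beta\end{pmatrix},\quad\beta>0.$$

**Lemma 2.** *In a suitable quantum chart at $m_j$, the Taylor series of $p$ is $(\Phi_j)_\star(q;\hbar)$, where $\Phi_j$ is admissible and $\Phi_j(\cdot\,;0)$ is the formal inverse of $(J,g_j)$.*

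*Proof.* This is the quantum Birkhoff normal form. Start from an Eliasson chart, and grade by $\deg z=1$, $\deg\hbar=2$. A linear combination $b$ of $p_1,p_2$ starts with $q_1+q_2+\mathrm{const}\cdot\hbar$.

The operator $X_{q_1+q_2}$ has eigenvalues $\pm1\pm i$ on linear forms. It is therefore diagonalizable on polynomials, with kernel $\mathbb C[q]$. Successive conjugations by $\exp(ia/\hbar)$, with $a$ real, make $b$ a series in $q$ and $\hbar$. The principal part is already in this form, so each $a$ can be taken divisible by $\hbar$. By Borel's lemma, the total conjugation is realized by a unitary pseudodifferential operator.

Any series commuting with $b$ is then also a series in $q$ and $\hbar$. To see this, subtract its component in the kernel and examine the lowest remaining term. Finally, ordinary series in $q,\hbar$ can be rewritten as star series. ∎

For admissible $\Phi$, $n\in\mathbb Z$ and an integer $l\ge0$, put
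$$\lambda_\Phi(n,l)=\hbar^{-1}\Phi(\hbar n,i\hbar y;\hbar)\in\mathbb C[[\hbar]]^2,\qquad y=|n|+2l+1.$$
Its constant term is
$$(n+\mu_1,\ \alpha n+\mu_2+i\beta y),\tag{1}$$
so the $\lambda_\Phi(n,l)$ are distinct. Let $\operatorname{Res}\Phi$ be the set of these formal resonances.

### 4.2. The trace gives all the resonances

**Lemma 3.** *The spectrum determines the multiset $\bigsqcup_j\operatorname{Res}\Phi_j$.*

*Proof.* Let $\chi\in C_c^\infty(\mathbb R^2)$ equal $1$ near $0$, with no other critical value in its support. By (Q2) and (Q3), for each $t\in\mathbb R^2$,
$$\operatorname{Tr}\big(\chi(P)e^{it\cdot P}\big)\sim\sum_{r\ge-2}\hbar^rT_r(t),\qquad T_r(t)=\int_Me^{it\cdot F}a_r(z,t)\,\omega^2.$$
Here $a_r$ is polynomial in $t$, with compactly supported coefficients.

For $t\neq0$, the only critical points of $t\cdot F$ on the support are the $m_j$, and they are non-degenerate. Stationary phase gives $T_r\sim\sum_dT_{r,d}$ as $|t|\to\infty$, with $T_{r,d}$ homogeneous of degree $d$. Each $T_{r,d}$ is a spectral invariant. It is a sum of contributions of the $m_j$, each depending only on the Taylor series in Lemma 2.

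**The model.** For $u\in\mathbb R^2$ put $\zeta=u_2+iu_1$, acting on $x\in\mathbb R^2=\mathbb C$ by multiplication. Then $e^{iu\cdot\hat q}\psi(x)=|e^{\hbar\zeta}|\,\psi(e^{\hbar\zeta}x)$. The Weyl symbol of this operator is
$$\exp_\star(iu\cdot q)=\Big|\cosh\frac{\hbar\zeta}2\Big|^{-2}\exp\Big(\frac{2i}\hbar\,\xi\cdot\big(\tanh\tfrac{\hbar\zeta}2\big)x\Big).$$
As oscillatory integrals, $\int e^{i\xi\cdot wx}dz=(2\pi)^2|w|^{-2}$ for $w\in\mathbb C^*$. Therefore
$$(2\pi\hbar)^{-2}\!\int\exp_\star(iu\cdot q)\,dz=Z(\hbar u),\qquad Z(u)=\frac1{4|\sinh(\zeta/2)|^2}.$$
For $u_2>0$, multiplying two geometric series gives
$$Z(u)=\sum_{n\in\mathbb Z,\ l\ge0}e^{inu_1-(|n|+2l+1)u_2}.\tag2$$

**The contribution of $m_j$.** Write $\Phi_j=A_jc+R_j(c;\hbar)$. As Taylor series,
$$\exp_\star(it\cdot p)=\Big[e^{it\cdot R_j(-i\partial_u;\hbar)}\exp_\star(iu\cdot q)\Big]_{u=A_j^Tt}.$$
The stationary phase expansion is obtained by writing this as $e^{iu\cdot q}$ times a power series, and integrating term by term.

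Only finitely many terms contribute to each pair $(r,d)$. To see this, give $z,\hbar,t$ the weights $1,2,-2$. The pair $(r,d)$ fixes the weight and the power of $\hbar$. All terms of $t\cdot R_j(q;\hbar)$ have positive weight, except $\hbar\,t\cdot\mu$, which has weight zero and carries a factor $\hbar$.

Integrating, and then replacing $t$ by $t/\hbar$, we obtain
$$\sum_{r,d}\hbar^{r-d}T_{r,d}(t)=\sum_j\Big[e^{i\hbar^{-1}t\cdot R_j(-i\hbar\partial_u;\hbar)}Z(u)\Big]_{u=A_j^Tt}=:\sum_{w\ge0}\hbar^wZ_w(t),$$
where each $Z_w$ is expanded in homogeneous terms at $t=0$.

Each $Z_w$ is a finite sum of derivatives of $Z$, evaluated at the points $A_j^Tt$ and multiplied by polynomials and exponentials in $t$. Since $|u|^2Z(u)$ is analytic at $0$, the homogeneous expansion converges for small $t\ne0$. Also, $Z_w$ is analytic on $\{t_2>0\}$, because there $u_2=\beta_jt_2>0$. So the spectrum determines $Z_w$ on this half-plane. There, (2) gives
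$$\sum_w\hbar^wZ_w(t)=\sum_j\sum_{\lambda\in\operatorname{Res}\Phi_j}e^{it\cdot\lambda},\tag3$$
and each $\hbar$-coefficient converges absolutely.

**Reading off the resonances.** Group the terms of (3) by the constant term $\kappa$ of $\lambda$. The coefficient of $\hbar^w$ becomes $\sum_\kappa e^{it\cdot\kappa}Q_{\kappa,w}(t)$. The polynomials $Q_{\kappa,w}$ have degree at most $w$. Their coefficients, and the number of $\kappa$ with $\operatorname{Im}\kappa_2$ below a given bound, grow polynomially.

Such an expansion is unique. Indeed, suppose that it sums to zero, and let $t_2\to\infty$ with $t_1$ fixed. After removal of their common decaying factor, the non-zero terms with least $\operatorname{Im}\kappa_2$ form a finite exponential polynomial with real frequencies that tends to zero. It therefore vanishes identically, for every $t_1$, which is a contradiction.

For each $\kappa$ we thus know the finite sum $\sum e^{it\cdot(\lambda-\kappa)}\in\mathbb C[t][[\hbar]]$. Its homogeneous parts in $t$ give the number of the elements $t\cdot(\lambda-\kappa)$ and all their power sums. These elements lie in the integral domain $\mathbb C[[\hbar]][t]$, so Newton's identities determine their multiset. ∎

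### 4.3. Separating the pinches

**Lemma 4.** *If two finite families of admissible series have the same multiset $\bigsqcup\operatorname{Res}\Phi$, then they have the same multiset of classical parts $\Phi(\cdot\,;0)$.*

*Proof.* Write $\Psi\sim\Phi$ if $\Psi(c;\hbar)=\Phi(c_1+s\hbar,c_2;\hbar)$ for some $s\in2\mathbb Z$. Equivalent series have the same classical part. Below, all series are members of one of the two families.

For an equivalence class $\mathcal K$, let $e(\mathcal K)$ be its number of members in the first family minus its number in the second. Let $f_{\mathcal K}$ be the corresponding signed sum of the indicator functions of the sets $\operatorname{Res}\Phi$. The hypothesis says $\sum f_{\mathcal K}=0$. It suffices to prove that every $e(\mathcal K)$ is zero.

If $\Psi\sim\Phi$ with shift $s$, then
$$\operatorname{Res}\Psi=\{\hbar^{-1}\Phi(\hbar x,i\hbar y;\hbar):\ x,y\in\mathbb Z,\ x+y\text{ odd},\ y>|x-s|\}.$$
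These cones differ only in strips along their edges. So there is an $l_0$ such that
$$f_{\mathcal K}(\lambda_\Phi(n,l))=e(\mathcal K)\qquad\text{whenever }\Phi\in\mathcal K,\ l>l_0.\tag4$$

Suppose that some $e(\mathcal K)$ is non-zero. Among such classes choose one with $\beta$ minimal, and take $\Phi\in\mathcal K$. Let $l>l_0$ and $n>0$. By (4), the point $\lambda_\Phi(n,l)$ lies in the support of $f_{\mathcal K'}$ for some $\mathcal K'\ne\mathcal K$. Thus
$$\lambda_\Phi(n,l)=\lambda_\Psi(n',l')\qquad\text{for some }\Psi\in\mathcal K'.$$
If $e(\mathcal K')\neq0$, then $\beta_\Psi\ge\beta_\Phi$. If $e(\mathcal K')=0$, then $l'\le l_0$ by (4).

By (1), we have $n'=n+s_\Psi$, where $s_\Psi=\mu_{\Phi,1}-\mu_{\Psi,1}$, and
$$\beta_\Phi(n+2l+1)=\beta_\Psi(|n'|+2l'+1).$$
Fix $l$ and take $n$ large. This equation forces $\beta_\Psi\le\beta_\Phi$, with equality if $l'\le l_0$. So $\beta_\Psi=\beta_\Phi$ in both cases. It follows that $s_\Psi$ is even and that
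$$\Phi(\hbar n,i\hbar y;\hbar)=\Psi(\hbar(n+s_\Psi),i\hbar y;\hbar),\qquad y=n+2l+1.\tag5$$

The pairs $(n,y)$ with $l>l_0$, and with $n$ large depending on $l$, are Zariski dense in $\mathbb C^2$. There are finitely many $\Psi$, so one of them satisfies (5) on a Zariski dense set. Each $\hbar$-coefficient of (5) is polynomial in $(n,y)$. Hence (5) holds identically, and $\Psi\sim\Phi$. This contradicts $\mathcal K'\neq\mathcal K$. ∎

**Proof of Theorem A.** We have shown that $B$, $C$ and $\Lambda$ agree. Lemmas 2–4 show that the unordered jets agree. Proposition 1 gives the remaining assertions. ∎

**Proof of Corollary C.** A list with at most two entries has only one cyclic order. If a fiber has $k\ge3$ pinches, then $S_1$ and $S_2$ are Lagrangian spheres meeting transversally at one point. Their intersection matrix $\left(\begin{smallmatrix}-2&\pm1\\ \pm1&-2\end{smallmatrix}\right)$ is negative definite. This is impossible if $b_2^-\le1$. It is also impossible on the cotangent bundle of a surface, where $b_2\le1$. ∎

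## 5. Exchanging two pinches

From now on we are in case (T). Fix a fiber over $0\in C$ with $k\ge2$ pinches, and a small disc $D$ around $0$.

### 5.1. A common quantum circle action

**Lemma 5.** *On $F^{-1}(D)$ there is a real symbol $\mathsf J=f_\star(p)$, with $f=J+O(\hbar)\in C^\infty(D)[[\hbar]]$, that equals $q_1$ in a suitable quantization of the Eliasson chart at each pinch.*

*Proof.* Let $a$ be a symbol with principal part $J$ on a circle-invariant open set. Let $\Theta_a$ be the time-$2\pi$ automorphism generated by $\frac i\hbar[a,\cdot\,]$. Call $a$ *periodic* if $\Theta_a=\mathrm{id}$. For $r\ge1$, Duhamel's formula gives
$$\Theta_{a+\hbar^rb}=\Theta_a+2\pi\hbar^rX_{\langle b_0\rangle}+O(\hbar^{r+1}),\tag6$$
where $\langle\cdot\rangle$ denotes the circle average.

**Existence of a periodic symbol.** Suppose that $a=f_\star(p)$ and $\Theta_a=\mathrm{id}+\hbar^rY+O(\hbar^{r+1})$. Since $\Theta_a$ is an automorphism fixing $p$, the operator $Y$ is a symplectic vector field with $YF=0$.

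The closed form $\iota_Y\omega$ is therefore basic on the regular fibers. By density it equals $F^*\sigma^*\iota_Y\omega$, where $\sigma$ is a smooth section over $D$. Hence $Y=X_\phi$ for some real $\phi\in C^\infty(D)$. By (6), replacing $f$ by $f-\hbar^r\phi/2\pi$ removes $Y$. Induction gives a periodic $\mathsf J=f_\star(p)$.

**Uniqueness.** On a connected invariant set, two periodic symbols are conjugate up to an additive constant in $\hbar\mathbb C[[\hbar]]$. Indeed, suppose that they differ by $\hbar^rb$. Then $\langle b_0\rangle$ is constant by (6). We can solve $X_vJ=b_0-\langle b_0\rangle$ and remove this term by conjugating with $\exp_\star(i\hbar^{r-1}v)$. For real symbols, the conjugation is unitary and the constant is real.

The symbol $q_1$ is periodic in the Moyal algebra. So we can arrange that $\mathsf J=q_1+\nu_j$ in the chart at $m_j$, with $\nu_j$ constant. It remains to show that all the $\nu_j$ are equal, since we can then subtract their common value.

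**No automorphism shifts $q_1$.** Suppose that an automorphism of the formal Moyal algebra $\mathbb C[[z,\hbar]]$ sends $q_1$ to $q_1+\nu$. It is the product of a linear symplectic map and $\exp(\frac i\hbar\operatorname{ad}a)$, with $a$ of degree at least $3$ (see [Fe]). The linear part preserves $q_1$.

The exponential therefore commutes with $X_{q_1}$, and so does its logarithm. Hence $X_{q_1}a$ is central. It vanishes at $z=0$, so it is zero. Thus $a$ commutes with $q_1$, and $\nu=0$.

**Equality of the constants.** By the equivariant Weinstein theorem, a neighborhood $\mathcal N$ of $S_j$ is a disc bundle in $T^*S^2$, with $J$ the angular momentum. The lifted antipodal map $\iota$ preserves $\omega$ and $J$, and exchanges $m_j$ and $m_{j+1}$.

Both $[\omega]$ and $c_1(M)$ vanish on the Lagrangian sphere $S_j$, hence on $\mathcal N$. By (Q5), $\iota$ lifts to an automorphism $\hat\iota$ of the symbol algebra on $\mathcal N$. By uniqueness, we may assume that $\hat\iota(\mathsf J)=\mathsf J+\nu$. Apply the previous step to Taylor series at each of the two pinches. It gives $\nu_{j+1}=\nu_j+\nu$ and $\nu_j=\nu_{j+1}+\nu$. So $\nu_j=\nu_{j+1}$. ∎

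### 5.2. All pinches look alike on a shell

**Lemma 6.** *Let $h$ be a real circle-invariant Weyl symbol on a neighborhood $\mathcal U$ of $0\in\mathbb R^4$. Assume that its principal part is $G(q)$, with $G(0)=0$ and $\partial_2G(0)>0$. For every sufficiently small $R$, some unitary Fourier integral operator commuting with $\hat q_1$ conjugates $h$ to a symbol equal to $q_2$ near the sphere $|z|=R$. It quantizes a symplectomorphism with compact support in $\mathcal U\setminus0$.*

*Proof.* **A time function.** Choose a smooth positive function $\rho(q)\ge|q|$ that equals $|q|$ for $|q|\ge1$. Define
$$T=\begin{cases}\ \ \frac12\log(|x|^2/\rho)&\text{where }|x|^2>\rho,\\ -\frac12\log(|\xi|^2/\rho)&\text{where }|\xi|^2>\rho,\\ \ \ \frac12\log(|x|/|\xi|)&\text{where }|q|>1.\end{cases}$$
The first two domains are disjoint, and the formulas agree on the other overlaps. Let $Y$ be the union of the three domains. Its complement is a compact neighborhood of $0$.

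On $Y$, the function $T$ is smooth and invariant, and $X_{q_2}T=1$. The map
$$(q,T):Y\to\mathbb R^3\setminus\Delta,\qquad\Delta=\{T=0,\ |q|\le1\},$$
is a principal circle bundle. Bounded sets have bounded preimages under it.

**The principal symbol.** For $s\in[0,1]$ put
$$G_s=(1-s)q_2+sG,\qquad f_s=\partial_sG_s/\partial_2G_s,\qquad K_s=f_s(q)\,T.$$
The Hamiltonian flow $\psi_s$ of $K_s$ projects to
$$\dot q_1=0,\qquad\dot q_2=-f_s(q),\qquad\dot T=\partial_2f_s(q)\,T.\tag7$$
Thus $G_s(q)\circ\psi_s=q_2$ as long as the flow stays in $Y$.

If $G$ is linear, then (7) is linear. For a large fixed $r$, the image of the sphere $|z|=r$ is far from the origin of $\mathbb R^3$. Its trajectories therefore avoid $\Delta$ for $0\le s\le1$.

For general $G$, the functions $G(\varepsilon q)/\varepsilon$ converge in $C^\infty_{\rm loc}$ to the linear part of $G$. For all small $\varepsilon$, their trajectories from $|z|=r$ thus stay in a fixed compact subset of $Y$. Cut off $K_s$ invariantly outside a neighborhood of that subset, and rescale $z$ by $\sqrt\varepsilon$. This solves the classical problem for $R=r\sqrt\varepsilon$. Conjugate $h$ by the quantum propagator of the resulting Hamiltonian.

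**Lower-order terms.** Fix a closed shell around $|z|=R$ near which $h_0=q_2$. Suppose that $h=q_2+\hbar^na+O(\hbar^{n+1})$ near this shell. Extend $a$ to an invariant function with compact support in the rescaled $Y$, and regard it as a function of $(q,T)\in\mathbb R^3$.

Then $v=\int_{-\infty}^Ta\,dT$ solves $X_{q_2}v=a$. Cut off $v$ away from the shell. Conjugation by $\exp(i\hbar^{n-1}\operatorname{Op}v)$ removes $a$ near the same closed shell. Induction and Borel summation finish the proof. All the generators are invariant, so their Weyl quantizations commute with $\hat q_1$. ∎

### 5.3. The exchange

Take two consecutive pinches $m_1,m_2$. Apply Lemma 6 to $h=p_2$ in the charts of Lemma 5, with the same $R$ for both. We obtain quantum charts $U_1,U_2$ with disjoint domains, and radii $r_1<r_2$, such that in both charts
$$(\mathsf J,p_2)=(q_1,q_2)\qquad\text{near }\{r_1\le|z|\le r_2\}.$$
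Since $\partial_1J\neq0$, the pair $(\mathsf J,p_2)$ determines $p$ order by order. Hence $p$ has the same expression near the two shells.

Let $O_j\supset O_j^-$ be the closed balls of radii $r_2$ and $r_1$ in the chart $U_j$. Put
$$V=U_1^*U_2+U_2^*U_1.$$
Near $O_1\cup O_2$, this is a microlocally unitary involution that exchanges the two balls.

Define $p'$ to be the symbol of $VPV$ on $O_1\cup O_2$, and to be $p$ outside $O_1^-\cup O_2^-$. The definitions agree on the shells. So $p'$ is a pair of commuting real symbols. Let $F'$ be its principal part.

We can quantize $p'$ by *exactly* commuting self-adjoint operators $P'$, by the argument of [PS]. Any self-adjoint quantization has a commutator of norm $\delta=O(\hbar^\infty)$. Group the eigenvalues of $P_1'$ into maximal chains with consecutive gaps at most $\sqrt\delta$. Make $P'_1$ constant on each chain, and delete the entries of $P_2'$ between different chains. Each deleted entry has modulus at most $\sqrt\delta$. The dimension is $O(\hbar^{-2})$, so both operators change by $O(\hbar^\infty)$.

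**The fibers of $F'$.** Let $K=F(O_1^-\cup O_2^-)$, a compact subset of $\operatorname{int}D$. Fibers over points outside $K$ are unchanged.

Let $c\in K$. The fiber $F^{-1}(c)$ is connected and is not contained in an Eliasson chart, so it meets some $\partial O_j^-$. Hence $|(J,H)(c)|\le r_1^2/2$. Since $(J,H)=q$ near each $\partial O_j$, the fiber meets each $\partial O_j$ in exactly two circle orbits. The flow of $H$ enters $O_j$ transversally at one of them, $\gamma_j^-$, and leaves at the other, $\gamma_j^+$.

The quotient $F^{-1}(c)/S^1$ is a topological circle, oriented by $X_H$. The balls cut two disjoint arcs out of it. The fiber of $F'$ is obtained by exchanging these arcs, preserving their orientations. In particular, it is connected.

The map $F'$ has the same local singularities as $F$. So $F'$ is almost-toric, and its necklace over $0$ is that of $F$ with $g_1$ and $g_2$ transposed.

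## 6. Transplantation

### 6.1. Microlocal solutions

We work along a sequence $\hbar\to0$, with points $\lambda=\lambda(\hbar)\in\mathbb R^2$ tending to some $c\in\operatorname{int}B$. All families of vectors are polynomially bounded in $1/\hbar$. The sign $\equiv$ denotes microlocal equality modulo $O(\hbar^\infty)$. A *solution* is a family $u$ with $(P-\lambda)u\equiv0$. By ellipticity, solutions vanish off $F^{-1}(c)$.

At a regular point of the fiber, there is a quantum chart in which $P-c\equiv\hbar D_x$. This follows from the Darboux–Carathéodory theorem and the Poincaré lemma; see [V1]. In this chart every solution has the form
$$u\equiv a\,e^{i(\lambda-c)\cdot x/\hbar}\tag8$$
for a scalar *amplitude* $a=a(\hbar)$. Amplitudes in overlapping charts have comparable moduli, up to $O(\hbar^\infty)$.

This has two consequences on a connected set of regular points of the fiber. A solution that vanishes at one point vanishes on the whole set. If a solution has amplitude at least $\hbar^N$ in modulus, then every other solution is a scalar multiple of it on that set.

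The next lemma is a positive commutator argument of a familiar kind; compare [BFRZ].

**Lemma 7.** *A global solution of norm one does not vanish at any regular point of $F^{-1}(c)$.*

*Proof.* We show that vanishing at one regular point implies vanishing on the whole fiber, and hence $u=O(\hbar^\infty)$. For a regular fiber this is clear. Otherwise, it suffices to show that if $u\equiv0$ on $\Gamma_{j-1}$, then $u\equiv0$ on $\Gamma_j$ and at $m_j$.

Work in an Eliasson chart at $m_j$. There $P_2$ has Weyl symbol $h=G(q)+O(\hbar)$, with $\beta=\partial_2G(0)>0$. Locally, $\Gamma_j$ is $\{\xi=0,\ x\ne0\}$.

**Vanishing on $\Gamma_j$.** Let $\theta$ be a non-increasing radial cutoff with small support, equal to $1$ near $0$. By self-adjointness,
$$\big\langle\tfrac i\hbar[P_2,\operatorname{Op}\theta]u,u\big\rangle=O(\hbar^\infty).\tag9$$
Only $\Gamma_j$ contributes to the left side.

Suppose that $u\not\equiv0$ on $\Gamma_j$. Pass to a subsequence on which its amplitude at some point satisfies $|a|\ge\hbar^N$. By (8), a further subsequence of $u/a$ has a semiclassical measure on $\Gamma_j$ with everywhere positive density. By (9), the integral of $X_{h_0}\theta$ against this measure is zero. But on $\Gamma_j$ the function $X_{h_0}\theta=\beta\,x\cdot\partial_x\theta$ is non-positive and not identically zero. This is a contradiction.

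**Vanishing at $m_j$.** Now $w=(\operatorname{Op}\theta)u$ is a solution microlocalized at $0$. Let $b=(|x|^2-|\xi|^2)/2$. Since $b$ is quadratic and invariant, the symbol of $\frac i\hbar[P_2,\operatorname{Op}b]$ is
$$X_hb=\partial_2G(q)\,|z|^2+\hbar\,O(|z|).$$
The first term quantizes to $\sum_i\hat z_i\operatorname{Op}(\partial_2G)\hat z_i+O(\hbar^2)$. We may modify symbols away from $0$, so we may assume that $\operatorname{Op}(\partial_2G)\ge\beta/2$.

Put $E^2=\sum_i\|\hat z_iw\|^2$. The expectation of the commutator in $w$ is $O(\hbar^\infty)$. Therefore
$$\tfrac\beta2E^2\le \mathrm{const}\cdot\big(\hbar E\|w\|+\hbar^2\|w\|^2\big)+O(\hbar^\infty).$$
The harmonic oscillator bound $E^2\ge2\hbar\|w\|^2$ lets us absorb the terms in parentheses. Hence $E$ and $w$ are $O(\hbar^\infty)$. ∎

**Lemma 8.** *For each compact subset of $\operatorname{int}B$, there is an $N_0$ such that, for small $\hbar$, the joint eigenvalues in it are simple and at least $\hbar^{N_0}$ apart.*

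*Proof.* Otherwise, along some sequence, two orthonormal joint eigenvectors have eigenvalues that differ by $O(\hbar^\infty)$ and converge to some $c$. By (8), a unit linear combination of them has amplitude zero at a chosen regular point of the fiber. This contradicts Lemma 7. ∎

### 6.2. Proof of Theorem B

There are finitely many focus-focus fibers, and adjacent transpositions generate all permutations. So it suffices to treat the pair $P,P'$ of §5.3. Their relation is symmetric, and Lemmas 7 and 8 apply to both. Take $D$ closed.

**Step 1: every point of $\Sigma_\hbar\cap D$ is within $O(\hbar^\infty)$ of $\Sigma'_\hbar$, uniformly.**

Suppose not. Then along a sequence there are unit eigenvectors $u$ of $P$, with eigenvalues $\lambda\to c\in D$, such that $\operatorname{dist}(\lambda,\Sigma_\hbar')\ge\hbar^N$. If $c\notin K$, then $(P'-P)u=O(\hbar^\infty)$, a contradiction. So let $c\in K$.

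By Lemma 7, we may pass to a subsequence on which the amplitudes of $u$ at all four circles $\gamma_j^\pm$ are bounded below by a power of $\hbar$. Near these circles $VPV\equiv P$, so $Vu$ is also a solution. Hence
$$Vu\equiv\tau_\pm u\quad\text{near }\gamma_1^\pm,$$
where the scalars $\tau_\pm$ and their inverses are polynomially bounded. Since $V^2\equiv1$,
$$Vu\equiv\tau_\pm^{-1}u\quad\text{near }\gamma_2^\pm.$$

The four circles cut the fiber of $F'$ into four pieces. Define $u'$ near these pieces as follows.

| Piece | $u'$ |
|---|---|
| inside $O_1$, from $\gamma_1^-$ to $\gamma_1^+$ | $\tau_-^{-1}\,Vu$ |
| outside, from $\gamma_1^+$ to $\gamma_2^-$ | $\tau_-^{-1}\tau_+\,u$ |
| inside $O_2$, from $\gamma_2^-$ to $\gamma_2^+$ | $\tau_+\,Vu$ |
| outside, from $\gamma_2^+$ to $\gamma_1^-$ | $u$ |

Each entry solves $(P'-\lambda)u'\equiv0$ near its piece, and consecutive entries agree near their common circle. A microlocal partition of unity therefore gives a global $u'$ with $(P'-\lambda)u'=O(\hbar^\infty)$.

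The norm of $u'$ is bounded below by a power of $\hbar$, because $u'\equiv u$ near $\gamma_1^-$. The spectral theorem gives $\operatorname{dist}(\lambda,\Sigma_\hbar')=O(\hbar^\infty)$, a contradiction.

The same statement holds with $P$ and $P'$ exchanged.

**Step 2: the multiplicities match.**

Choose a closed disc $D_1$ with $K\subset\operatorname{int}D_1$ and $D_1\subset\operatorname{int}D$. Fix a large $N$. Partition $\Sigma_\hbar\cup\Sigma'_\hbar$ into clusters by linking points at distance at most $\hbar^N$. Each cluster has diameter $O(\hbar^{N-2})$.

A cluster that meets $D_1$ contains exactly one eigenvalue of each system, by Lemma 8 and Step 1.

For any other cluster, let $\Pi,\Pi'$ be the two spectral projectors. By (Q3), $(P-P')\Pi=O(\hbar^\infty)$ uniformly. The cluster is $\hbar^N$-separated from the rest of $\Sigma_\hbar'$, so $(1-\Pi')\Pi=O(\hbar^\infty)$. The same holds with the roles exchanged. Thus $\Pi$ and $\Pi'$ have equal rank.

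Since $N$ is arbitrary, an optimal bijection $\Sigma'_\hbar\to\Sigma_\hbar$ moves points by $O(\hbar^\infty)$.

**Step 3: exact equality.**

In an orthonormal joint eigenbasis of $P'$, replace each eigenvalue by its partner in $\Sigma_\hbar$. This changes $P'$ by $O(\hbar^\infty)$. The result is a commuting pair of self-adjoint Berezin–Toeplitz operators with symbol $p'$ and joint spectrum exactly $\Sigma_\hbar$.

By Theorem A, $F'$ is a shuffle of $F$. By §5.3, it has the required necklaces. ∎

## 7. Proof of Corollary D

Let $M$ be the blow-up of $\mathbb P^1\times\mathbb P^1$, with coordinates $(w,y)$, at $k$ distinct points $(w_j,0)$ with $|w_j|=1$. Rotation of $y$ lifts to $M$. Choose an ample line bundle with the same degree on all exceptional curves, and an invariant Kähler form prequantized by it. Let $J$ be the moment map.

Let $h$ be a Morse function on $\mathbb P^1$ that vanishes on the unit circle and has only the critical points $0$ and $\infty$. Put $F=(J,h(w))$. Its components Poisson commute.

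The fixed set of the circle action consists of two curves, on which $J$ is extremal, and $k$ points $m_j$, one on each exceptional curve. Away from the $m_j$, the map $w$ is a submersion. The gradient of $J$ is tangent to its fibers. So, away from the fixed set, $F$ is critical only on the curves $w=0$ and $w=\infty$.

Along each of these four curves, one component of $F$ has a transversally non-degenerate extremum. The singularities there are elliptic.

Near $m_j$ there are holomorphic coordinates $(u,v)$, of weights $(1,-1)$, with $w-w_j=uv$. The quadratic parts of the two components are $\pm(a|u|^2-b|v|^2)$ and $\operatorname{Re}(\eta_juv)$, where $a,b>0$ and $\eta_j\ne0$. So $m_j$ is a focus-focus point. Its coefficient $\beta_j$ from §4.1 is proportional to $|dh(w_j)|$. Choose $h$ so that the $\beta_j$ are distinct.

Thus $F$ is semitoric, and it has connected fibers by [V3]. The exceptional curves have equal areas, so the values $J(m_j)$ coincide. All $k$ pinches therefore lie on one fiber.

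Quantize $J$ by its Kostant–Souriau operator, which is a Toeplitz operator by Tuynman's formula. Quantize $h(w)$ by its Toeplitz operator. These operators commute, because $h(w)$ is invariant.

Theorem B now gives $(k-1)!$ systems with the same joint spectrum, one for each cyclic order of the $\beta_j$. The exchange of §5.3 preserves $J$, so all of them are semitoric.

Suppose that two of them satisfy $F'\circ\varphi=(F_1,f(F))$, where $\varphi$ is a diffeomorphism and $\partial_2f>0$. The determinant of the Hessian of $t\cdot F$ at $m_j$ is proportional to
$$\big((t_1+\alpha_jt_2)^2+\beta_j^2t_2^2\big)^2.$$
Hence $\varphi$ multiplies all the $\beta_j$ by the value of $\partial_2f$ at the focus-focus value. The two systems have the same set of $\beta_j$, so this factor is $1$.

The map $\varphi$ also preserves adjacency of pinches. So the two cyclic orders agree up to reversal. If $\varphi$ is symplectic, it preserves the direction of the flow as well, and the two orders are equal. ∎
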